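\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}

\title{A sharp phase transition with a mean-field equation of state\\
for the $N$-vector model in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the nearest-neighbour $N$-vector model on $\Z^d$, with $N\ge1$ arbitrary and $d$ larger than an absolute constant, we prove that the phase transition is sharp and continuous, and that on both sides of it the magnetisation obeys the mean-field equation of state up to constant factors. The proof uses a lace expansion that requires no monotonicity of correlations.
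\end{abstract}

\section{Main result}

Let $\Omega=2d$, let $D(x)=\Omega^{-1}1_{|x|=1}$ with $|x|$ the Euclidean norm, and put $J(x,y)=\beta D(y-x)$. Let $\Lambda$ be a finite subset of $\Z^d$, or a torus $\T$ of even side length. In the $N$-vector model each $x\in\Lambda$ carries a spin $\vp_x\in\mathbb R^N$ with $|\vp_x|^2=N$. The expectation $\la\cdot\ra_\Lambda$ has density proportional to
\[
\exp\Big(\frac12\sum_{x,y\in\Lambda}J(x,y)\,\vp_x\cdot\vp_y+h\sum_{x\in\Lambda}\vp^1_x\Big)
\]
with respect to uniform measure. The cases $N=1,2,3$ are the Ising, XY and Heisenberg models.

For $h\ge0$, the magnetisation $M(\beta,h)$ is the right derivative in $h$ of the infinite-volume pressure. Thus $M(\beta,0)$ is the spontaneous magnetisation. On a torus we write $\bar\vp=|\T|^{-1}\sum_x\vp_x^1$. Mean-field theory predicts that, near the critical point, $M$ behaves like $\mathcal M(\beta-\beta_c,h)$, where
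\[
\mathcal M(y,h)=\text{the largest real root $x$ of }x^3-yx=h .
\]

Throughout, $c,C$ and the constants in $O(\cdot)$ are absolute, whereas $c',C'$ may depend on $d$ and $N$. All are positive and may change from line to line.

\begin{theorem}\label{thm1}
There are absolute constants $d_0$ and $\epsilon_0>0$ such that, for $d\ge d_0$ and $N\ge1$, there is a $\beta_c\in[1,1+C/d]$ with the following properties.

{\rm(i)} If $\beta<\beta_c$ and $h=0$, then $\la\vp_0\cdot\vp_x\ra_\T$ decays exponentially in the distance from $0$ to $x$, uniformly in large $\T$. If $\beta\le\beta_c$, then $M(\beta,0)=0$.

{\rm(ii)} If $\beta>\beta_c$ and $h=0$, then $\liminf_{\T\uparrow\Z^d}\la\bar\vp^2\ra_\T>0$ and $M(\beta,0)>0$.

{\rm(iii)} If $|\beta-\beta_c|\le\epsilon_0$ and $0\le h\le\epsilon_0$, then
\[
c'\mathcal M(\beta-\beta_c,h)\le M(\beta,h)\le C'\mathcal M(\beta-\beta_c,h).
\]
\end{theorem}

\noindent{\bf Remark.} Parts (i) and (ii) say that long-range order begins exactly where exponential decay ends. Part (iii) contains the mean-field exponents
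\[
M(\beta,0)\asymp(\beta-\beta_c)_+^{1/2},\qquad M(\beta_c,h)\asymp h^{1/3},
\]
and the crossover between them. The theorem is expected to hold for all $d>4$. We do not reach that range, and we have not computed $d_0$.

\medskip
The proof also describes the two-point function up to the critical point. We write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$.

\begin{theorem}\label{thm2}
For $d\ge d_0$, $N\ge1$, $h=0$ and $\beta\le\beta_c$, the limit $G^\beta(x)=\lim_{\Lambda\uparrow\Z^d}\la\vp^1_0\vp_x^1\ra_\Lambda$ exists. Uniformly in $k$ and $\beta<\beta_c$,
\[
\hat G^\beta(k)=\frac{1+O(1/d)}{\beta_c-\beta\hat D(k)},
\]
and $G^{\beta_c}(x)$ is asymptotic to a positive multiple of $|x|^{2-d}$.
\end{theorem}

Van der Hofstad and Slade \cite{HS05} used a lace expansion identity for the susceptibility to locate the percolation transition at every polynomial scale in $1/d$. They observed that the corresponding series of Gerber and Fisher \cite{GF74}, for the critical temperature of the $N$-vector model, had no rigorous basis for general $N$. Behind this lies a more basic question: does that model have a single critical temperature, and what happens there? Theorem~\ref{thm1} answers this question in high dimensions. We do not study the series itself.

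For the Ising model, sharpness was proved in \cite{ABF87}, and mean-field exponents for $d>4$ in \cite{A82,AF86}. Lace expansions have been developed for the Ising model \cite{S07} and for weakly coupled $|\vp|^4$ models with one or two components \cite{BHH21}. The random walk method of \cite{DMPS26} covers spread-out XY and $|\vp|^4$ models, again with at most two components, for $\beta\le\beta_c$. These works rely on correlation inequalities. As noted in \cite{BHH21}, the obstacle to $N\ge3$ is the absence of the second Griffiths inequality.

For general $N$, the infrared bound \cite{FSS76} and an elementary high-temperature bound confine the transition to an interval $[1,1+O(1/d)]$, and mean-field theory is accurate up to errors that vanish as $d\to\infty$ \cite{BC03}. Neither result describes the critical behaviour at fixed $d$. Renormalisation group methods apply to weakly coupled $|\vp|^4$ models with any number of components, at and above the critical temperature \cite{ST16,P25}. To our knowledge, sharpness for $N\ge3$, and the exponents $1/2$ and $1/3$ for $N\ge2$, have not appeared in the literature for this model in any dimension $d\ge3$.

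Our starting point is the random walk representation of \cite{Sy69,BFS82}. The closest predecessor of our expansion is \cite{BHH21}, where the Griffiths inequality shows that obstacles can only decrease the two-point function. Without it, an obstacle repels the walk locally but may attract it from a distance. We construct a supersolution which shows that the repulsion pays for the attraction, uniformly over all sets of obstacles. To enter the ordered phase, we regard the long loops as obstacles. Jensen's inequality and the infrared bound then give the lower bounds on $M$, and a capacity argument gives the upper bound. The latter replaces a contact repulsion by a spread-out potential, an idea due to Dyson for the Bose gas \cite{D57,LY98}.

\section{The random walk representation}\label{sec2}

We assume from now on that $d$ is large. We write $\delta_x$ for the indicator of $x$, $\delta=\delta_0$, and $D^j$ for the $j$-fold convolution of $D$. Kernels act on functions as matrices.

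\subsection{Walks in an environment}

For a nearest-neighbour walk $\om=(\om_0,\dots,\om_{|\om|})$, let $J(\om)$ be the product of $J$ over its steps, and let
\[
\ell(\om)=\sum_{i\le|\om|}\delta_{\om_i},\qquad \ell^-(\om)=\sum_{i<|\om|}\delta_{\om_i}.
\]
There are two kinds of \emph{object}.
\begin{itemize}
\item A \emph{loop} is a closed walk $\gamma$ with $|\gamma|\ge2$. It has activity $\frac N2J(\gamma)/|\gamma|$ and occupation field $\ell^-(\gamma)$.
\item An \emph{open walk} is any walk $\om$. It has activity $\frac12h^2J(\om)$ and occupation field $\ell(\om)$.
\end{itemize}
Put $\lambda=2/N\le2$ and $\nu(k)=\prod_{i=0}^{k-1}(1+\lambda i)^{-1}$. For $n:\Lambda\to\N=\{0,1,\dots\}$, define
\[
Z_n=\sum_{r\ge0}\frac1{r!}\sum_{o_1,\dots,o_r}\ \prod_{i=1}^r\text{activity}(o_i)\prod_{x\in\Lambda}\nu(n_x+k_x),
\]
where $k$ is the total occupation field of the objects $o_i$ in $\Lambda$. Let $\E_n$ be the corresponding expectation on collections of objects, and set
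\[
W_n(\om)=J(\om)\frac{Z_{n+\ell(\om)}}{Z_n},\qquad
W^-_n(\om)=J(\om)\frac{Z_{n+\ell^-(\om)}}{Z_n},\qquad
G_n(x,y)=\sum_{\om:x\to y}W_n(\om).
\]

The mean of a monomial of degree $2k$ in one spin is $\nu(k)$ times its mean for a standard Gaussian vector. Expanding the exponential and applying Wick's theorem therefore shows that $Z_0$ is the partition function, and that
\begin{align}
\la\vp_x^1\ra&=h\sum_yG_0(x,y),\label{rep1}\\
\la\vp_x^1\vp_y^1\ra&=G_0(x,y)+h^2\sum_{\om_0=x,\ \om'_0=y}J(\om)J(\om')\frac{Z_{\ell(\om)+\ell(\om')}}{Z_0}.\label{rep2}
\end{align}
All $Z_n$ are finite, since $\nu(n+k)\le\nu(n)\nu(k)$.

The weight $W_n$ is invariant under reversal. Under concatenation,
\[
W_n(\om\circ\om')=W_n^-(\om)\,W_{n+\ell^-(\om)}(\om'),
\]
and likewise for $W^-$. Finally, let $\mathcal S$ be a set of loops closed under change of root, and let $W^{\mathcal S}$ denote the weight when only objects in $\mathcal S$ are allowed. Summing over these objects first gives
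\begin{equation}\label{mix}
W_n(\om)=\E_n\big[W^{\mathcal S}_{n+m}(\om)\big],
\end{equation}
where $m$ is the occupation field of the objects not in $\mathcal S$. The same holds for $W^-$.

Now take $h=0$, and let $a_n(x)=Z_{n+\delta_x}/Z_n$. Then $W_n(\om)$ is $J(\om)$ times the product of the factors $a_{n+\delta_{\om_0}+\dots+\delta_{\om_{i-1}}}(\om_i)$ over $0\le i\le|\om|$, and $W_n^-(\om)$ omits the last factor. The identity $\nu(k)=(1+\lambda k)\nu(k+1)$ gives
\begin{equation}\label{rec}
\frac1{a_n(x)}=1+\lambda n_x+\sigma_n(x),\qquad
\sigma_n(x)=\lambda\,\E_{n+\delta_x}[k_x]=\sum_{\gamma:x\to x}W^-_{n+\delta_x}(\gamma).
\end{equation}
The last sum is over loops, and arises by moving the root of a loop to a visit to $x$. In particular $a_n\le1$. The same recursion holds in the model restricted to $\mathcal S$, with $\gamma\in\mathcal S$.

By dominated convergence, $Z_n/\prod_x\nu(n_x)$, $a_n$ and $\sigma_n$ extend continuously to $n\in(\N\cup\{\infty\})^\Lambda$. Setting $n_x=\infty$ deletes $x$. An \emph{environment} is a function $m:\Z^d\to\N\cup\{\infty\}$. It is \emph{finite} if it equals $\infty$ outside a finite set, and \emph{local} if it is finite-valued with finite support. So far $\sigma_m$, $W_m$ and $G_m$ are defined for finite $m$.

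The next lemma compares two temperatures.

\begin{lemma}\label{comp}
Let $t=\log(\beta/\beta_0)$, $T\le\infty$ and $\epsilon>0$. Let $\sigma,W$ refer to $\beta_0$, and let $\tilde\sigma,\tilde W$ refer to $\beta$ with only loops of length at most $T$ allowed. Suppose that, for all finite $m$ and all $x$,
\[
\sum_{\gamma:x\to x,\,|\gamma|\le T}W_m^-(\gamma)\big(e^{(|t|+\epsilon)|\gamma|}-1\big)+\sum_{\gamma:x\to x,\,|\gamma|>T}W^-_m(\gamma)<\epsilon .
\]
Then $|\tilde\sigma_m-\sigma_m|<\epsilon$ for all finite $m$. Hence $\tilde W_m(\om)$ and $e^{t|\om|}W_m(\om)$ agree within a factor $e^{\pm\epsilon(|\om|+1)}$, and likewise for $W^-$.
\end{lemma}

\begin{proof}
Fix $\Lambda$. The set of $m\in(\N\cup\{\infty\})^\Lambda$ with $\max_x|\tilde\sigma_m(x)-\sigma_m(x)|\ge\epsilon$ is compact. If it is nonempty, it has an element $m$ that is maximal in the pointwise order. Let $x$ attain the maximum for this $m$. Then $m_x<\infty$, since otherwise both terms vanish.

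Every factor $a_n$ in the last sum in \eqref{rec} has $n\ge m+\delta_x$. By maximality, $\tilde a_n$ and $a_n$ agree within a factor $e^{\pm\epsilon}$. The hypothesis now gives $|\tilde\sigma_m(x)-\sigma_m(x)|<\epsilon$, a contradiction.
\end{proof}

\subsection{Bounds that are uniform in the environment}

Let $s_j=\sup_xD^j(x)$, and define
\[
w_\alpha(j)=(1+j/\Omega)^{\alpha d},\qquad H=\sum_{j\ge0}w_{0.01}(j)D^j,\qquad H_+=H-\delta .
\]
We prove in Section~\ref{prelim} that
\begin{equation}\label{sj}
\sum_{j\ge1}(1+j)^5w_{0.42}(j)s_j\le C/d .
\end{equation}
In particular, $(H*H_+)(0)\le C/d$ and $H^{*6}(0)\le C$.

Suppose that $\beta\le2$ and $G_m(x,y)\le2H(y-x)$ for all finite $m$. Since $H*D\le H_+$, the sum of $W^-_m$ over walks from $x$ to $y$ is at most $4H(y-x)$. If the trivial walk is excluded, it is at most $4H_+(y-x)$. Cutting a walk at marked times then gives
\begin{equation}\label{mom}
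\sum_{\om:x\to y}|\om|^2W_m^-(\om)\le CH^{*3}(y-x),\qquad
\sum_{\gamma:x\to x}|\gamma|W^-_m(\gamma)\le C/d .
\end{equation}

Let $q(k)=\lambda k/(1+\lambda k)$ with $q(\infty)=1$, let $q_m(x)=q(m_x)$, and let $\chi_m(x)=\sum_yG_m(x,y)$. The following proposition is proved in Sections~\ref{sec4} and~\ref{sec5}. In it, $G_0$ refers to the zero environment on $\Z^d$, and $\chi(\beta)=\chi_0(0)$.

\begin{prop}\label{key}
There is a $\beta_c\in[1,1+C/d]$ such that, for $\beta\le\beta_c$, $\sigma_m$ extends to all environments, continuously for pointwise convergence. With $W_m$ and $G_m$ defined from this extension, the following hold for all environments $m,n$.

{\rm(i)} For $\beta\le\beta_c$, $G_m(x,y)\le H(y-x)$. Also, for a function $u\ge0$ with $\sum u\le C/d$,
\begin{equation}\label{lip}
|\sigma_m(x)-\sigma_n(x)|\le\sum_{w:\,m_w\ne n_w}u(x-w)\,q(|m_w-n_w|).
\end{equation}

{\rm(ii)} For $\frac12\le\beta'\le\beta\le\beta_c$, and likewise for $W^-$,
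\[
W_m^\beta(\om)=W_m^{\beta'}(\om)\exp\big[\big(|\om|+O((|\om|+1)/d)\big)\log(\beta/\beta')\big].
\]

{\rm(iii)} For $\beta<\beta_c$, $\chi(\beta)=(1+O(1/d))/(\beta_c-\beta)$ and $\chi_m\le2\chi$. Also, $\chi(\beta_c)=\infty$.

{\rm(iv)} For $\frac12\le\beta<\beta_c$ and bounded $f$,
\[
\sum_x\sup_{m,y}G_m(y,y+x)\le C'\chi,\qquad G_mq_m\le4,\qquad |G_m(f-D*f)|\le C'\|f\|_\infty .
\]
\end{prop}

We will also use a simple consequence of $\sup_{m,x}\chi_m(x)<\infty$. Cutting at one marked time shows that $\sum_{\om_0=x}|\om|W_m^-(\om)$ is then bounded. Hence
\begin{equation}\label{expo}
\sup_{m,x}\sum_{\om_0=x,\ |\om|=r}W_m^-(\om)\quad\text{decays exponentially in $r$,}
\end{equation}
because this quantity tends to zero and is submultiplicative.

\section{The equation of state}\label{sec3}

In this section we deduce Theorem~\ref{thm1} from Proposition~\ref{key}. Weights on the torus, in a field $h\ge0$, are written $W^\T$, and $M_\T=\la\vp^1_0\ra_\T$. In the four lemmas below,
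\[
t=\log(\beta/\beta_c),\qquad T\ge10\text{ is an integer with }|t|\le1/T,\qquad\beta'=\beta_ce^{-1/T},
\]
and $\T$ is large, depending on $T$, $d$ and $N$. By Proposition~\ref{key}(iii), $\chi_m\le CT$ at $\beta'$.

\begin{lemma}\label{red}
Let $B$ be a cube in $\T$, identified with a cube in $\Z^d$. In $B$, let $m$ be the occupation field of all objects except the loops in $B$ of length at most $T$. Outside $B$, let $m=\infty$. Then, for $\om$ in $B$,
\[
W_n^\T(\om)=\E_n\Big[W^{\beta_c}_{n+m}(\om)\,e^{t|\om|+O((|\om|+1)/(dT))}\Big].
\]
If also $|\om|\le2T$, then $W_n^\T(\om)\le C\,\E_n[W^{\beta'}_{n+m}(\om)]$. Both statements hold for $W^-$.
\end{lemma}

\begin{proof}
Apply \eqref{mix}, and then Lemma~\ref{comp} with $\beta_0=\beta_c$. For $\epsilon\le1/T$, the sum in its hypothesis is at most $(C/T)\sum_\gamma|\gamma|W_m^-(\gamma)\le C/(dT)$, by \eqref{mom}. So $\epsilon$ may be taken of order $1/(dT)$. The second statement follows from Proposition~\ref{key}(ii).
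\end{proof}

\subsection{The upper bound}

The idea is that open walks rarely meet, so the capacities of their initial segments nearly add, while the total capacity per site is bounded.

\begin{lemma}\label{upper}
If $h>0$ and $T\ge C'$, then $M_\T\le C'\max\{hT,\,1/(hT^2)\}$.
\end{lemma}

\begin{proof}
Fix $z\in(0,1)$, and let $R_z=(1-zD)^{-1}$ on $\T$. For $X\subset\T$, let $f_X(x)$ be the expectation of $z$ raised to the hitting time of $X$ by simple random walk from $x$. Put $e_X=(1-zD)f_X$. Then $0\le e_X\le1_X$, and
\[
\operatorname{cap}(X):=\sum e_X=(1-z)\sum f_X\le(1-z)|\T| .
\]
For a measure $\pi$ on $X$, with mass $|\pi|$, we have $\operatorname{cap}(X)\ge2|\pi|-(\pi,R_z\pi)$. This holds because $R_z$ is positive definite and $R_ze_X=1$ on $X$. Applying it to $e_Y+\pi$ on $X\cup Y$ gives
\begin{equation}\label{cap}
\operatorname{cap}(X\cup Y)\ge\operatorname{cap}(Y)+2|\pi|-(\pi,R_z\pi)-2(\pi,f_Y).
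\end{equation}

By \eqref{rep1}, the expected number of open walks per site is $p=hM_\T/2$. By Lemma~\ref{red}, those of length at most $2T$ contribute at most $Ch^2T$. So either $M_\T\le ChT$, or the open walks longer than $2T$ have density at least $p/2$. Assume the latter.

For each such walk $\om^i$, choose $j_i$ independently and uniformly in $\{T+1,\dots,2T\}$. Let $\pi_i$ be the occupation measure of its first $j_i$ vertices, and let $f_i=f_X$ with $X$ the set visited by all other open walks. We add the supports of the $\pi_i$ one at a time in \eqref{cap}, with $\pi=\kappa\pi_i$ for a constant $\kappa>0$. Since $f_X$ is increasing in $X$,
\begin{equation}\label{capsum}
(1-z)|\T|\ge\sum_i\big[2\kappa|\pi_i|-\kappa^2(\pi_i,R_z\pi_i)-2\kappa(\pi_i,f_i)\big].
\end{equation}

Let $\Psi(\pi_i,X)$ be either of the last two inner products. To bound $\E_0\sum_i\Psi$, write $\om^i$ as an initial segment $\eta$ with $j_i$ vertices, then one step, then a remainder $\om'$. Fix $\om'$ and the other open walks, and let $n$ be their total occupation field. Summing over the loops gives $\eta$ the zero-field weight $W^\T_n(\eta)$. The remaining sum, over $\om'$ and the other open walks, is at most $\sum_{\om'}W_0^\T(\om')=|\T|M_\T/h$. Reversing $\eta$ and applying Lemma~\ref{red}, we obtain
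\begin{equation}\label{first}
\frac1{|\T|}\E_0\sum_i\Psi\le\frac{Cp}T\,\sup_{X,m,x}\ \sum_{\eta_0=x,\,|\eta|<2T}W_m^{\beta'}(\eta)\,\Psi(\ell(\eta),X).
\end{equation}
Here $X$ and $f_X$ are lifted periodically to $\Z^d$, and the supremum is over environments with $m\ge1$ on $X$.

For large $\T$, $R_z(x,y)\le2H(y-x)$ at distances up to $2T$. Cutting $\eta$ at two times, the sum in \eqref{first} for $(\pi,R_z\pi)$ is at most $CT\cdot\sum_yH(y)^2\cdot T\le CT^2$.

For $(\pi,f_X)$, cutting at one time bounds the sum by $CT\,(G_mf_X)(x)$. Now
\[
(1-z)f_X=e_X-z(f_X-D*f_X),\qquad e_X\le1_X\le q_m/q(1).
\]
So Proposition~\ref{key}(iv) gives $G_mf_X\le C'/(1-z)$. Taking expectations in \eqref{capsum},
\[
1-z\ge\kappa pT-C\kappa^2pT-C'\kappa p/(1-z).
\]
With the constants of this inequality, choose $\kappa=1/(4C)$ and $1-z=4C'/T$. Then $4C'/T\ge\kappa pT/2$, which is the desired bound on $p$.
\end{proof}

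\subsection{The lower bound}

Let $\theta$ be $\lambda$ times the expected number of visits to $0$ by open walks and by loops longer than $T$. We use the infrared bound \cite{FSS76}: for $h\ge0$ and $k\ne0$ in the dual of $\T$,
\begin{equation}\label{irb}
0\le\sum_x\la\vp_0^1\vp_x^1\ra_\T\,e^{ik\cdot x}\le\frac1{\beta(1-\hat D(k))}.
\end{equation}

\begin{lemma}\label{dens}
$\theta\le C'\la\bar\vp^2\ra_\T+ChTM_\T+CT^{-3}$.
\end{lemma}

\begin{proof}
Define
\[
g(x)=\frac2T\sup_n\sum_{\om:x\to0,\ T/2<|\om|\le T}W_n^{\T,-}(\om).
\]
Lemma~\ref{red} and Proposition~\ref{key}(iv) give $\|g\|_1\le C'$. Lemma~\ref{red} and \eqref{mom} give $\|g\|_2\le CT^{-3}\|H^{*3}\|_2\le CT^{-3}$.

As in \eqref{rec}, the loops contribute to $\theta$ the sum of $W_0^{\T,-}(\gamma)$ over $\gamma:0\to0$ with $|\gamma|>T$. Remove the last $j$ steps of $\gamma$ and the step before them, and average over $j\in(T/2,T]$. This bounds the contribution by $\sum_xG^\T_0(0,x)(Jg)(x)$.

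Next, consider a visit to $0$ by an open walk. Visits preceded by at most $T$ steps contribute at most $ChTM_\T$, by reversal and Lemma~\ref{red}. For the other visits, remove in the same way the $j+1$ steps preceding the visit. What remains is a pair of walks, as in the second term of \eqref{rep2}. Since $\lambda\le2$, we conclude that
\[
\theta\le\sum_x\la\vp^1_0\vp_x^1\ra_\T\,(Jg)(x)+ChTM_\T .
\]
By \eqref{irb}, Parseval's identity and \eqref{sj}, the function $\la\vp_0^1\vp_x^1\ra_\T-\la\bar\vp^2\ra_\T$ has $\ell^2$ norm at most $C$ for large $\T$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{jensen}
Let $c_j=\sum_{\om_0=0,\,|\om|=j}W_0^{\beta_c}(\om)$. Along any sequence of tori $\T\uparrow\Z^d$ on which $\theta\to\theta_\infty$,
\[
\liminf\sum_{\om_0=0,\,|\om|=j}W_0^\T(\om)\ge c_j\exp\big[tj-(j+1)\big(2\theta_\infty+C/(dT)\big)\big].
\]
\end{lemma}

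\begin{proof}
At $\beta_c$, \eqref{rec} and \eqref{lip} give $a_{n+m}(y)\ge a_n(y)\exp[-\lambda m_y-(u*q_m)(y)]$. Let $m$ be as in Lemma~\ref{red}, and let $B'$ be the set of sites at distance more than $T$ from $B^c$. For $w\in B'$ we have $\E_0q_m(w)\le\lambda\E_0m_w=\theta$. Hence, for $y\in B'$,
\[
\E_0[\lambda m_y+(u*q_m)(y)]\le2\theta+\sum_{w\notin B'}u(y-w).
\]
Apply Jensen's inequality in Lemma~\ref{red}. Then let $\T\uparrow\Z^d$, and finally $B\uparrow\Z^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1} assuming Proposition~\ref{key}]
The pressure is even and convex in $h$. Therefore, for $0\le h<h'$,
\begin{equation}\label{convex}
\limsup M_\T(h)\le M(\beta,h)\le\liminf M_\T(h'),\qquad\limsup\la\bar\vp^2\ra_\T\le M(\beta,h)^2 .
\end{equation}
The last inequality follows from Chernoff's bound, which confines $\bar\vp$ asymptotically between the two one-sided derivatives of the pressure.

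Suppose first that $\beta<\beta_c$. Apply \eqref{mix}, with $\mathcal S$ the set of all loops in a large cube. By \eqref{expo}, there is an $r$ such that on large tori the $r$-step walks from any site have total weight $W_n^{\T,-}$ at most $\frac12$, for all $n$. Similarly, the walks of fewer than $r$ steps have total weight $W^\T_n$ at most $2\chi$. Cutting walks into blocks of $r$ steps gives exponential decay. It also gives $M_\T\le4h\chi$, so
\begin{equation}\label{b1}
M(\beta,h)\le Ch/(\beta_c-\beta)\qquad(\beta<\beta_c).
\end{equation}

Now let $|\beta-\beta_c|\le\epsilon_0$ and $h\le\epsilon_0$, with $\epsilon_0$ small. Put $\tau=|t|\vee h^{2/3}$, assume that $\tau>0$, and take $T=\lfloor1/\tau\rfloor$. Lemma~\ref{upper} at field $h'=2\tau^{3/2}$, together with \eqref{convex}, gives
\begin{equation}\label{b2}
M(\beta,h)\le C'\tau^{1/2}.
\end{equation}
When $T<C'$, this bound is trivial since $M\le\sqrt N$. Letting $h\downarrow0$ at $\beta_c$ gives $M(\beta_c,0)=0$, which completes (i).

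By Lemma~\ref{dens}, \eqref{convex} and \eqref{b2}, we have $\theta_\infty\le C'\tau$. By Proposition~\ref{key}(ii)--(iii), for $0<y\le\frac14$,
\[
\sum_jc_je^{-yj}\ge c\,\chi(\beta_ce^{-2y})\ge c/y .
\]
Summing Lemma~\ref{jensen} over $j$ and using \eqref{rep1}, we get
\begin{equation}\label{b3}
M(\beta,h)\ge c'h/\tau .
\end{equation}
When $\tau\ge c'$, the term $j=0$ suffices for this.

Next take $t>0$ and $h=0$. Since $G_0^\T\le1$, the left side in Lemma~\ref{jensen} is at most $(2j+1)^d$. But $\sum_jc_j=\chi(\beta_c)=\infty$, so $2\theta_\infty+C/(dT)\ge t$, and hence $\theta_\infty\ge t/4$. The term $CT^{-3}$ in Lemma~\ref{dens} is at most $t/8$ when $\epsilon_0$ is small. Therefore
\begin{equation}\label{b4}
M(\beta,0)^2\ge\liminf\la\bar\vp^2\ra_\T\ge c't .
\end{equation}
For $\beta\ge\beta_c+\epsilon_0$, \eqref{irb} and $\la(\vp_0^1)^2\ra=1$ directly give $\liminf\la\bar\vp^2\ra_\T\ge1-(1+C/d)/\beta>0$. This proves (ii).

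Finally, $\mathcal M(\beta-\beta_c,h)$ is of order $h^{1/3}$ when $h\ge|t|^{3/2}$. Otherwise it is of order $h/|t|$ for $t<0$, and of order $t^{1/2}$ for $t>0$. So (iii) follows from \eqref{b1}--\eqref{b4} and the monotonicity of $M$ in $h$.
\end{proof}

\section{The lace expansion}\label{sec4}

From now on $h=0$. We prove Proposition~\ref{key} by a bootstrap argument, with hypothesis
\begin{equation}\label{hyp}
\beta\le2\quad\text{and}\quad G_m(x,y)\le2H(y-x)\ \text{ for all finite $m$ and all $x,y$}.
\end{equation}
We assume \eqref{hyp} in Sections~\ref{sec41} and~\ref{sec42}. Define
\[
\|f\|=\inf\Big\{\sum_j\alpha_jw_{0.4}(j):\ \alpha_j\ge0,\ |f|\le\sum_j\alpha_jD^j\Big\}.
\]
This norm dominates the $\ell^1$ norm, and it is submultiplicative under convolution.

In a product of two lines, we bound the longer one by its supremum:
\begin{equation}\label{prod}
H_+(x)H(y)\le\sum_{i\ge1,\,j\ge0}w_{0.01}(i)w_{0.01}(j)s_{i\vee j}\big[D^i(x)1_{i\le j}+D^j(y)1_{j<i}\big].
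\end{equation}
By \eqref{sj}, the coefficients here, weighted by $w_{0.4}(i\wedge j)$, have sum at most $C/d$.

\subsection{Dependence on the environment}\label{sec41}

Change the factors $a_n$ along a walk to $a_m$, one at a time. This gives the resolvent identity
\begin{equation}\label{res}
G_n(x,z)-G_m(x,z)=\sum_y\sum_{\om:x\to y}W_m(\om)\,V_{m,n}(\om)\,G_{n+\ell^-(\om)}(y,z),
\end{equation}
where
\[
V_{m,n}(\om)=\lambda(m_y-n_y)+\sigma_{m+\ell^-(\om)}(y)-\sigma_{n+\ell^-(\om)}(y).
\]

\begin{lemma}\label{lipl}
The bound \eqref{lip} holds for finite environments, with a function $u$ such that $\|u\|\le C/d$.
\end{lemma}

\begin{proof}
Fix a finite $\Lambda$. Let $u_\Lambda(x,w)$ be the supremum of $|\sigma_{n+k\delta_w}(x)-\sigma_n(x)|/q(k)$ over $n\in\N^\Lambda$ and $k\ge1$. It is finite, since $\sigma_n(x)=(G_{n+\delta_x}J)(x,x)\le4H_+(0)$.

Apply \eqref{res} to this formula for $\sigma$, with $m=n+k\delta_w$. The last factor $a$ of $W_m(\om)$, multiplied by $|V_{m,n}|$, is at most $q(k)[\delta_w(y)+u_\Lambda(y,w)]$. Hence
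\[
u_\Lambda(x,w)\le16\sum_y(HH_+)(x-y)\,[\delta_w(y)+u_\Lambda(y,w)].
\]
By \eqref{prod}, $\|HH_+\|\le C/d$. Iteration gives $u_\Lambda(x,w)\le u(x-w)$, with $u=\sum_{r\ge1}(16HH_+)^{*r}$. Now change the environment one site at a time, and pass to infinite values by continuity.
\end{proof}

Given any environment $m$, set it to $\infty$ outside $\Lambda$. By the lemma, $\sigma(x)$ converges uniformly in $m$ as $\Lambda\uparrow\Z^d$. The limit $\sigma_m(x)$ is continuous in $m$, is covariant under the lattice symmetries, and obeys \eqref{lip} and $0\le\sigma_m\le C/d$.

The bound \eqref{mom} controls long walks uniformly. So $G_m(x,y)$ is also the limit of its finite-volume versions, is continuous in $m$, and is at most $2H(y-x)$. In particular, $G_0(0,x)=\lim_\Lambda\la\vp_0^1\vp^1_x\ra_\Lambda$ and $G_0(0,0)=1$.

\subsection{The function $\Pi$}\label{sec42}

Let $m$ be local. We apply \eqref{res} with $n=0$, and then repeatedly to the factor $G_{\ell^-(\om)}$ that it produces. This is the inclusion-exclusion form of the lace expansion \cite{BS85,HS90}. The result is
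\begin{equation}\label{lace}
G_m=G_0+Q_mG_0,\qquad Q_m(x,z)=\sum_{r\ge1}(-1)^r\sum_{\om^1,\dots,\om^r}\prod_{i=1}^rW_{m_i}(\om^i)V_{m_i,0}(\om^i).
\end{equation}
Here $\om^1\circ\dots\circ\om^r$ runs from $x$ to $z$, $m_1=m$, and $m_{i+1}=\ell^-(\om^i)$. The estimates below show that $Q_m(x,\cdot)$ converges absolutely in $\ell^1$, and that the remainder tends to zero.

Put $U=\delta+u$, and let $y_i$ be the endpoint of $\om^i$. The last factor $a$ of $W_{m_i}(\om^i)$, multiplied by $|V_{m_i,0}|$, is at most $(U*q_{m_i})(y_i)$. For $i\ge2$, this is at most $2\sum_{s<|\om^{i-1}|}U(y_i-\om^{i-1}_s)$. We cut $\om^{i-1}$ at the marked vertex $v_{i-1}=\om_s^{i-1}$, and sum over the pieces from last to first using \eqref{hyp}. This leads to the ladder diagrams
\[
Y(x,z)=\sum_{r\ge1}64^r\sum\ \prod_{i=1}^rH_+(y_i-v_i)\,H(v_{i+1}-y_i)\,U(y_{i+1}-v_i),
\]
where $v_1=0$, $y_1=x$, $v_{r+1}=y_{r+1}=z$, and the other vertices are summed.

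In the term $r=1$ of \eqref{lace}, we keep the sign of the contribution of $\lambda m_y$. Thus, for bounded $f$,
\begin{equation}\label{Qb}
|Q_mf+G_m(\lambda mf)|\le G_m(E|f|),\qquad Ef(v)=\sum_{x,z}e(x,z)\,q_m(v+x)f(v+z),
\end{equation}
where
\[
e(x,z)=u(x)\delta(z)+\sum_{x'}U(x-x')Y(x',z).
\]

\begin{lemma}\label{ladder}
Both marginals of $Y$, and both marginals of $e$, have norm at most $C/d$.
\end{lemma}

\begin{proof}
Apply \eqref{prod} to each pair $H_+(y_i-v_i)H(v_{i+1}-y_i)$, and bound each $U$ by a series in $D$. Then $y_i$ remains joined by a line $D^j$ to exactly one of $v_i,v_{i+1}$, and $v_i$ is joined to $y_{i+1}$. In the order $y_1,v_1,\dots,y_r,v_r,z$, each vertex but the last is joined to exactly one later vertex. The diagram is therefore a tree.

Summing over all vertices other than $0$ and $x$, or other than $0$ and $z$, leaves a single power of $D$. Its exponent is at most the sum of the exponents in the tree. Since $w_{0.4}$ is submultiplicative, the $r$th term has norm at most $(C\|U\|/d)^r$. The claim for $e$ follows.
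\end{proof}

Splitting off the first step of a walk gives $G_0(0,\cdot)=a_0(0)[\delta+(JG_{\delta_0})(0,\cdot)]$. We regard $G_0$ as a function of one variable and insert \eqref{lace}. This gives
\begin{equation}\label{Gamma}
\Gamma*G_0=\delta,\qquad\Gamma=(1+\sigma_0(0))\delta-\beta D-\Pi,\qquad\Pi(z)=(JQ_{\delta_0})(0,z).
\end{equation}
The function $\Pi$ has the symmetries of the lattice, and $|\Pi(z)|\le\sum_xY(x,z)$. Hence $\|\Pi\|\le C/d$ and $\sum_z|z|^2|\Pi(z)|\le C/d$. With $\mu=\hat\Gamma(0)$, it follows by symmetry that
\begin{equation}\label{Gk}
\mu=1-\beta+O(1/d),\qquad\hat\Gamma(k)=\mu+(\beta+O(1/d))(1-\hat D(k)).
\end{equation}
If $\chi<\infty$, then $\mu=1/\chi>0$, so $\beta\le1+C/d$.

Two further bounds follow from Lemma~\ref{heat} below:
\begin{equation}\label{decay}
|\Pi(x)|\le C'(1+|x|)^{-1.6d},\qquad H(x)\ge c'(1+|x|)^{-d}.
\end{equation}

\subsection{The bootstrap}

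The following improvement of \eqref{hyp} is proved in Section~\ref{sec5}.

\begin{prop}\label{improve}
Assume \eqref{hyp}, $\beta\ge\frac12$ and $\chi<\infty$. Then $G_m(x,y)\le H(y-x)$ and $\chi_m\le2\chi$ for all environments $m$, and the three bounds of Proposition~\ref{key}(iv) hold.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{key} assuming Proposition~\ref{improve}]
Let $\bar\chi(\beta)$ be the supremum of $\chi_m(x)$ over $x$ and finite $m$. Call $\beta\le2$ \emph{good} if $\bar\chi(\beta)<\infty$ and $G_m\le H$ for all finite $m$. Since $a_m\le1$, every $\beta<1$ is good. By Fatou's lemma, a good $\beta$ has $\chi<\infty$, and so is at most $1+C/d$.

Let $\beta_0\ge\frac12$ be good, and let $t=\log(\beta/\beta_0)$ be small. By \eqref{expo} and \eqref{mom}, the sum in Lemma~\ref{comp} with $T=\infty$ is at most $(C/d)(|t|+\epsilon)$, for small $|t|+\epsilon$. Hence
\begin{equation}\label{blip}
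|\sigma_m^\beta-\sigma_m^{\beta_0}|\le C|t|/d,\qquad W_m^\beta(\om)\le e^{2|t|(|\om|+1)}W_m^{\beta_0}(\om).
\end{equation}
Thus $\bar\chi(\beta)<\infty$.

By \eqref{expo} and \eqref{decay}, there is an $r$ such that walks longer than $r$ contribute at most $\frac12H$ to $G_m^\beta$, for all small $t$. The shorter walks contribute at most $\frac32H$ once $t$ is small enough. So \eqref{hyp} holds at $\beta$, and Proposition~\ref{improve} shows that $\beta$ is good.

Let $\beta_c$ be the supremum of those $\beta$ for which $[0,\beta]$ is good. Then $1\le\beta_c\le1+C/d$, and $\beta_c$ itself is not good. Finite-volume weights are continuous in $\beta$, so $G_m\le H$ still holds at $\beta_c$. Therefore $\bar\chi(\beta_c)=\infty$, and $\bar\chi(\beta)\to\infty$ as $\beta\uparrow\beta_c$. Proposition~\ref{improve} then gives $\chi(\beta_c)=\infty$ and $\chi(\beta)\to\infty$.

This proves (i) and (iv). Part (ii) follows by chaining the first bound in \eqref{blip}, and by continuity at $\beta_c$.

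It remains to estimate $\chi$. By (ii) and \eqref{expo}, $\chi$ is locally Lipschitz on $[\frac12,\beta_c)$, and almost everywhere
\[
\beta\frac{d\chi}{d\beta}=(1+O(1/d))\chi_1-\chi,\qquad
\chi_1=\sum_{\om_0=0}(|\om|+1)W_0(\om)=\sum_{\om_0=0}W_0^-(\om)\,\chi_{\ell^-(\om)}(\om_{|\om|}).
\]
By \eqref{lace}, $\chi_n=\chi\,(1+Q_n1)$ for local $n$. Marking a vertex of $\om$ as before, we find
\[
\sum_{\om_0=0}W_0^-(\om)\,\big|(Q_{\ell^-(\om)}1)(\om_{|\om|})\big|\le\chi\sum_{x,z}Y(x,z)\le C\chi/d .
\]
Also $\sum_{\om_0=0}W_0^-(\om)=1+\beta\chi$. Hence $\chi_1=\chi+\beta\chi^2+O(\chi^2/d)$, and $-\frac d{d\beta}\chi^{-1}=1+O(1/d)$. Integrating up to $\beta_c$ gives (iii) for $\beta\ge\frac12$. For $\beta<\frac12$, use \eqref{Gk} and $\chi_m\le2\le2\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The limit was constructed in Section~\ref{sec41}. The formula for $\hat G^\beta=1/\hat\Gamma$ follows from \eqref{Gk} and Proposition~\ref{key}(iii).

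By \eqref{decay}, $\Gamma$ converges in $\ell^1$ along some sequence $\beta\uparrow\beta_c$. The limit $\Gamma_*$ is lattice-symmetric, has $\hat\Gamma_*(0)=0$ and $\hat\Gamma_*(k)\ge c'|k|^2$, and obeys $|\Gamma_*(x)|\le C'(1+|x|)^{-(d+2+p)}$ with $p=0.6d-2$. By dominated convergence, $G^{\beta_c}$ is the inverse Fourier transform of $1/\hat\Gamma_*$. By \cite[Theorem~1.2]{LS24}, these properties imply asymptotics proportional to $|x|^{2-d}$ whenever $d>2$ and $p>0\vee\frac{d-8}2$.
\end{proof}

\section{Construction of the supersolution}\label{sec5}

This section proves Proposition~\ref{improve}, along with \eqref{sj} and \eqref{decay}. Fix a large integer $L$, and then take $d$ large. The constants $C$ in this section do not depend on $L$, but factors $e^{O(d)}$ may. We write
\[
A=Ld^2,\qquad\rho=\rho(y)=A+|y|^2,\qquad R=\sqrt\rho/d,
\]
\[
\Phi_k=(\rho/A)^{-kd},\qquad S_k=\sum_{j\ge A}(j/A)^{(1/2-k)d-1}D^j .
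\]
Two elementary bounds are used repeatedly. First, $(1+j)^5\le Cw_{0.2}(j)$. Second, for fixed $\alpha>0$ and $s=o(d^{-1}\log d)$, the concavity of $\log w_\alpha$ gives
\begin{equation}\label{conc}
e^{sj}\le w_\alpha(j)\qquad(0\le j\le A).
\end{equation}

\subsection{Preliminaries}\label{prelim}

Let $p_t$ be the kernel of rate-one continuous-time simple random walk on $\Z^d$. It is a product of $d$ one-dimensional kernels $p^{(1)}_{t/d}$. We have
\[
p^{(1)}_s(0)=\frac1\pi\int_0^\pi e^{-s(1-\cos x)}dx\le(1+s)^{-1/2}.
\]
Indeed, the integral is at most $1-s+\frac34s^2$, which suffices for $s\le\frac23$. It is also at most $(\pi/8s)^{1/2}$, which suffices for $s\ge\frac23$.

Since $D^{2i}(0)$ is decreasing, $D^{2i}(0)\le Cp_i(0)$. Also $s_j\le D^{2\lfloor j/2\rfloor}(0)$. Therefore
\begin{equation}\label{sup}
s_j\le Cw_{-1/2}(j).
\end{equation}
So the terms $j>\sqrt d$ contribute $O(e^{-c\sqrt d})$ to \eqref{sj}. Pairing opposite steps gives $D^{2i}(0)\le(2i-1)!!\,\Omega^{-i}$. Hence $s_j\le\min\{\Omega^{-1},(j/d)^{\lfloor j/2\rfloor}\}$ for $j\ge1$. As $w_{0.42}(j)\le e^j$, the terms $j\le\sqrt d$ contribute $O(1/d)$. This proves \eqref{sj}.

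Call $f(y)=g(\rho(y))$ \emph{regular} if $g>0$ and $|r^ig^{(i)}(r)|\le(2d)^ig(r)$ for $i=1,2,3$ and $r\ge A$. With $k=k(\rho)=-\rho g'/(dg)$, set
\begin{equation}\label{Delta}
\Delta f=g'+\frac{2|y|^2}dg''=\frac d\rho\Big[-k+\frac{2|y|^2}\rho\Big(k^2+\frac kd-\frac{\rho k'}d\Big)\Big]f .
\end{equation}

\begin{lemma}\label{taylor}
Let $f$ be regular and $|z|\le R(y)$. Then $cf(y)\le f(y+z)\le Cf(y)$. The average of $f(y+z)-f(y)$ over the images of $z$ under the lattice symmetries equals
\[
|z|^2\Delta f(y)+O\big(|z|^5d^2\rho^{-3/2}f(y)\big).
\]
\end{lemma}

\begin{proof}
Write $\rho(y+z)=\rho(1+v)$. Then $|v|\le3|z|/\sqrt\rho\le3/d$, which gives the first claim. The average of $v$ is $|z|^2/\rho$, and the average of $v^2$ is
\[
4|y|^2|z|^2/(d\rho^2)+|z|^4/\rho^2\le5|z|^4/(d\rho).
\]
Expand $g(\rho(1+v))$ to second order in $v$. The remainder is $O(d^3|v|^3g)$, and we bound one factor $|v|$ in it by $3|z|/\sqrt\rho$ before averaging.
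\end{proof}

\begin{lemma}\label{heat}
For $j\ge0$ and $x\in\Z^d$, with $\rho=\rho(x)$,
\begin{gather}
D^j(x)\le e^{O(d)}w_{-1/2}(j)\Big(1\wedge\frac{A+j}\rho\Big)^d,\label{hu}\\
\sum_{\rho\le i\le6\rho}D^i(x)\ge e^{-O(d)}\rho\,(d/\rho)^{d/2}.\label{hl}
\end{gather}
Consequently $S_k=e^{O(d)}d^{-d/2}\Phi_k$ for $0.4\le k\le0.8$, as a two-sided bound.
\end{lemma}

\begin{proof}
Lemma~\ref{taylor} gives $D*\rho^d\le\rho^d+Cd\rho^{d-1}$. By H\"older's inequality and induction, simple random walk $X_j$ from $0$ obeys $\E\rho(X_j)^d\le(A+Cj)^d$. If $X_j=x$, then one half of the walk has a displacement $x'$ with $\rho(x')\ge\rho(x)/4$. Markov's inequality for that half, and \eqref{sup} for the other half, give \eqref{hu}.

The standard bound $p_s^{(1)}(i)\ge cs^{-1/2}e^{-Ci^2/s}$ holds for $s\ge1\vee|i|$. For $t\in[2\rho,3\rho]$ we have $t/d\ge\sqrt\rho$, so $p_t(x)\ge e^{-O(d)}(d/\rho)^{d/2}$. The number of jumps by time $t$ lies outside $[\rho,6\rho]$ with probability at most $Ce^{-c\rho}$. This is negligible, since $\rho\ge d^2$. Integration over $t$ gives \eqref{hl}.

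The last claim follows by summing \eqref{hu} over $j\ge A$, and from \eqref{hl}.
\end{proof}

Let $\Theta=\sum_jw_{-0.4}(j)D^j$. Any $f$ with $\|f\|\le C/d$ obeys $|f|\le(C/d)\Theta$. By Lemma~\ref{heat},
\begin{equation}\label{tail}
\sum_{j>A}w_{-0.4}(j)D^j\le e^{O(d)}d^{-0.4d}S_{0.8}\le e^{O(d)}d^{-0.9d}\Phi_{0.8}.
\end{equation}
Together with $H\ge S_{0.49}$, this proves \eqref{decay}.

For the rest of the paper we assume the hypotheses of Proposition~\ref{improve}. Then $0<\mu\le1$. Suppose that $f$ is regular and
\begin{equation}\label{growth}
D^j*f\le Cw_{0.2}(j)f\qquad(j\ge0).
\end{equation}
If $\|P\|\le C/d$, then only the powers $D^j$ with $j>R$ contribute to $P(z)$ for $|z|>R$. Hence
\begin{equation}\label{far}
\sum_{|z|>R}|P(z)|\,\big(f(y+z)+f(y)\big)\le\frac C{dR^4}f(y)\le Cd^2\rho^{-3/2}f(y).
\end{equation}
Now $\mu\delta-\Gamma=\beta(D-\delta)+\Pi-\hat\Pi(0)\delta$. We use Lemma~\ref{taylor} for $|z|\le R$, and \eqref{far} for $|z|>R$. This gives
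\begin{equation}\label{action}
(\mu\delta-\Gamma)*f=(\beta+O(1/d))\Delta f+O(d^2\rho^{-3/2}f).
\end{equation}

\subsection{The test function}

Put $\xi=L'/\mu$, where $L'\ge A$ is a large constant depending on $d$. Define
\[
F_0=(\rho/A)^{1-d/2}\exp\Big[-\frac d{50}\Big(\frac A\rho\Big)^{1/2}\Big],\qquad F=F_0\,(1+\rho/\xi)^{-2}.
\]

\begin{lemma}\label{test}
$D^j*F\le17(1+j/A)^3F$ for all $j\ge0$, and
\[
(\Gamma-\mu\delta)*F\ge\big(c\sqrt L\,d^2\rho^{-3/2}-\mu/4\big)F .
\]
\end{lemma}

\begin{proof}
The function $F$ is regular, with
\[
k=\frac12-\frac1d-\frac1{100}\Big(\frac A\rho\Big)^{1/2}+\frac2d\,\frac\rho{\xi+\rho}\in[0.48,0.51],\qquad k'\ge0 .
\]
The bracket in \eqref{Delta} is at most $2k(k+\frac1d-\frac12)$, so
\begin{equation}\label{DF}
\Delta F\le\Big(\frac3\xi-\frac{\sqrt L}{110}\,d^2\rho^{-3/2}\Big)F .
\end{equation}
The same bound with $\xi=\infty$, together with Lemma~\ref{taylor}, shows that $D*F_0\le F_0$ when $L$ is large.

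If $\rho(y)\le\xi$, then $(D^j*F)(y)\le F_0(y)\le4F(y)$. Suppose that $\rho=\rho(y)>\xi$. The points $w$ with $\rho(w)\ge\rho/4$ contribute at most $16F(y)$ to $(D^j*F)(y)$.

The other points obey $|w-y|\ge\sqrt\rho/2$, and the sum of $F_0$ over them is at most $C'\rho$. They contribute at most $C'((A+j)/\rho)^3F_0(y)$. This follows from \eqref{hu} when $j\le\rho$, and from $D^j*F_0\le F_0$ when $j>\rho$. Since $F_0(y)\le4(\rho/\xi)^2F(y)$, their contribution is at most $C'(A+j)^3\xi^{-3}F(y)$. For large $L'$, this proves the first claim.

In particular \eqref{growth} holds for $F$, and the second claim follows from \eqref{action} and \eqref{DF}.
\end{proof}

\subsection{The barrier}

The next lemma trades a spread-out gain near an obstacle for a small cost at the obstacle itself. Put $\epsilon=d^{-1/2}$.

\begin{lemma}\label{barrier}
There is a function $\zeta\ge0$ with $\sum\zeta\le\frac12$ and $\zeta*F\le F/2$, such that
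\[
(\mu\delta-\Gamma)*\zeta\ge d^{-3/4}\Theta-5\epsilon\delta .
\]
\end{lemma}

\begin{proof}
Let $s=d^{-1}\sqrt{\log d}$ and $b_j=(1+j)^{-2}e^{-sj}$. We take $\zeta=\zeta_1+\zeta_2$, where
\[
\zeta_1=\epsilon\sum_{j\ge0}b_jD^j,\qquad\zeta_2=d^{-0.7d}\Phi_{0.55}.
\]
Since $\zeta_2\le e^{O(d)}d^{-0.2d}S_{0.55}$, the first two claims follow from the first bound in Lemma~\ref{test}.

\emph{The function $\zeta_1$.} We have $b_{j-1}-b_j\ge(s+\frac1{1+j})b_j$. Therefore
\[
\beta(D-\delta)*\zeta_1\ge\frac\epsilon2\sum_{j\ge0}\Big(s+\frac1{1+j}\Big)b_jD^j-5\epsilon\delta .
\]
Write $|\Pi|\le\sum_i\alpha_iD^i$, with $\sum_i\alpha_iw_{0.4}(i)\le C/d$. For $i\le A$, \eqref{conc} gives
\[
b_{j-i}\le(1+i)^2e^{si}b_j\le Cw_{0.4}(i)b_j .
\]
For $A<i\le j$, we have $w_{-0.4}(i)\le w_{-0.4}(j)e^{s(j-i)}$. Hence
\[
|(\Pi-\hat\Pi(0)\delta)*\zeta_1|\le\frac Cd\zeta_1+\sum_{j>A}w_{-0.4}(j)D^j .
\]
The term $(C/d)\zeta_1$ is absorbed by the term containing $s$. By \eqref{conc}, $w_{-0.4}(j)\le Cb_j/(1+j)$ for $j\le A$. Using also \eqref{tail}, we arrive at
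\begin{equation}\label{z1}
(\mu\delta-\Gamma)*\zeta_1\ge d^{-3/4}\Theta-5\epsilon\delta+\frac\epsilon4\sum_{j\ge0}\frac{b_j}{1+j}D^j-e^{O(d)}d^{-0.9d}\Phi_{0.8}.
\end{equation}

\emph{The function $\zeta_2$.} We first check \eqref{growth}. By Lemma~\ref{taylor}, $D*\zeta_2\le e^{C/d}\zeta_2$, which with \eqref{conc} covers $j\le A$. For $j>A$, we have $D^j*S_{0.55}\le(1+j/A)^{0.05d+1}S_{0.55}$. Lemma~\ref{heat} then gives
\[
D^j*\zeta_2\le e^{O(d)}(j/A)^{0.05d+1}\zeta_2\le w_{0.2}(j)\zeta_2 .
\]

Where $\rho\ge20A$, the bracket in \eqref{Delta} with $k=0.55$ is at least $0.02$. For large $L$, \eqref{action} therefore gives $(\mu\delta-\Gamma)*\zeta_2\ge c(d/\rho)\zeta_2$ there. This dominates the last term of \eqref{z1}.

Where $\rho<20A$, \eqref{action} gives $(\mu\delta-\Gamma)*\zeta_2\ge-Cd^{-0.7d}$. By \eqref{hl} and $sA=o(d\log d)$, the third term of \eqref{z1} is at least $d^{-d/2-o(d)}$ there. It dominates both this loss and the last term of \eqref{z1}.
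\end{proof}

\subsection{Proof of Proposition~\ref{improve}}

It suffices to treat local $m$. The bounds then extend to all environments, by continuity in $m$ and Fatou's lemma. For local $m$, the functions $G_0$, $\Gamma$ and $Q_m(x,\cdot)$ are summable, so \eqref{lace} and \eqref{Gamma} give $G_m\Gamma=1+Q_m$.

Let $f$ be either the constant $1$ or the function $F$, and put
\[
\tilde f=f-\zeta*(q_mf),\qquad\text{so that}\qquad f/2\le\tilde f\le f .
\]
By \eqref{Qb},
\begin{equation}\label{super}
G_m\big(\Gamma*\tilde f+\lambda m\tilde f-Ef\big)\le f .
\end{equation}
By Lemma~\ref{barrier} and $q_m\le\lambda m$,
\begin{equation}\label{gain}
\Gamma*\tilde f+\lambda m\tilde f\ge\frac\mu2f+(\Gamma-\mu\delta)*f+\frac{\lambda m}4f+d^{-3/4}\,\Theta*(q_mf).
\end{equation}
Since $G_m$ is a nonnegative kernel, we may insert any pointwise lower bound into \eqref{super}.

\medskip\noindent\emph{The choice $f=1$.} Lemma~\ref{ladder} gives $E1\le(C/d)\Theta*q_m$. Hence
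\[
G_m\big(\mu/2+\lambda m/4+E1\big)\le1 .
\]
This proves $\chi_m\le2\chi$ and $G_mq_m\le4$. With \eqref{Qb}, it also gives
\begin{equation}\label{Q1}
\sum_z|Q_m(x,z)|\le4 .
\end{equation}

\medskip\noindent\emph{The choice $f=F$.} We split the sum defining $EF(v)$ into three parts, with $R=R(v)$.
\begin{itemize}
\item If $|x|,|z|\le R$, then $F(v+z)\le CF(v+x)$.
\item If $|z|>R$, we apply \eqref{far} to the $z$-marginal of $e$.
\item If $|z|\le R<|x|$, then $F(v+z)\le CF(v)$, and we apply \eqref{far} to the $x$-marginal.
\end{itemize}
Thus
\[
EF\le\frac Cd\,\Theta*(q_mF)+Cd^2\rho^{-3/2}F .
\]
For large $L$, \eqref{super}, \eqref{gain} and Lemma~\ref{test} now give $G_m(\rho^{-3/2}F)\le F$. By translation covariance,
\begin{equation}\label{GF}
\sum_yG_m(x,y)\,(\rho^{-3/2}F)(y-v)\le F(x-v)\qquad(x,v\in\Z^d).
\end{equation}
The term $y=v$ shows that $G_m(x,v)\le C'F(x-v)$. Since $\sum F\le C'\xi\le C'\chi$, this proves the first bound in Proposition~\ref{key}(iv).

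Recall that $\beta\le1+C/d$. By \eqref{conc}, the walks of length less than $A$ contribute at most $\sum_{j<A}w_{0.01}(j)D^j$ to $G_m$. For the longer walks, we bound the last $A$ steps by $\beta^AD^A$. By \eqref{hu},
\[
\beta^AD^A\le e^{O(d)}d^{-d/2}\Phi_1\le e^{O(d)}d^{-d/2}\rho^{-3/2}F .
\]
By \eqref{GF} and Lemma~\ref{heat}, the longer walks therefore contribute at most
\[
e^{O(d)}d^{-d/2}\Phi_{0.49}\le e^{O(d)}S_{0.49}\le\sum_{j\ge A}w_{0.01}(j)D^j .
\]
The last step holds because $w_{0.01}(j)\ge(d/2)^{0.01d}(j/A)^{0.01d}$. This proves $G_m\le H$.

\medskip\noindent\emph{The remaining bound.} By \eqref{lace} and \eqref{Q1}, the last bound in Proposition~\ref{key}(iv) follows once we show that $G_0*(\delta-D)$ has $\ell^1$ norm at most $C'$. Its Fourier transform is $(1-\hat D)/\hat\Gamma$. Put
\[
\kappa=-\sum_x|x|^2\Gamma(x)=\beta+O(1/d),\qquad\psi=\mu+\kappa(1-\hat D).
\]
The function $(1-\hat D)/\psi=(1-\mu/\psi)/\kappa$ has Fourier coefficients of $\ell^1$ norm at most $2/\kappa$, because those of $\mu/\psi$ form a probability distribution. So it suffices to treat $\psi/\hat\Gamma$.

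Let $n=\lfloor d/2\rfloor+1$. By \eqref{decay}, $\hat\Gamma$ has bounded derivatives up to order $n$. By symmetry and the choice of $\kappa$, $\hat\Gamma-\psi$ vanishes to third order at $k=0$. Also $|\nabla^i\psi^{-1}|\le C'|k|^{-2-i}$ on $[-\pi,\pi]^d$, uniformly in $\mu$. Hence $g=(\hat\Gamma-\psi)/\psi$ obeys
\[
|\nabla^ig|\le C'|k|^{2-i}\qquad(i\le n).
\]
By \eqref{Gk}, $1+g\ge\frac12$, so $\psi/\hat\Gamma-1=-g/(1+g)$ obeys the same bounds. These are square integrable, since $n-2<d/2$. Thus $\psi/\hat\Gamma$ is bounded in the Sobolev space of order $n$. As $n>d/2$, the Cauchy--Schwarz inequality bounds the $\ell^1$ norm of its Fourier coefficients by $C'$. \qed

\end{document}
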